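\documentclass[11pt]{amsart}
\usepackage[a4paper,body={14.9cm,23cm},centering,includeheadfoot]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\newcommand{\BBC}{\mathbb C}
\newcommand{\BBR}{\mathbb R}
\newcommand{\BBQ}{\mathbb Q}
\newcommand{\CL}{\mathcal L}

\title[Coxeter arrangements and Solomon's descent algebra]
{Coxeter arrangements and Solomon's descent algebra:
  Linear characters from rotation numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

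\begin{abstract}
  A conjecture of Lehrer and Solomon, refined by Douglass, Pfeiffer, and
  R\"ohrle, decomposes the Orlik-Solomon character and the regular
  character of a finite Coxeter group into characters induced from linear
  characters of centralizers. For groups of rank at most eight it was
  established by machine computation. We define the linear characters by
  one formula, in terms of the action of a centralizer on roots, and give a
  short proof that uses no computer. The proof applies in every rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a finite Coxeter group, acting on its real reflection
representation $V$, and let $M$ be the space obtained from $\BBC\otimes V$
by removing the reflecting hyperplanes. Lehrer and Solomon \cite{LS}
conjectured that there are linear characters $\chi_w$ of the centralizers
$C_W(w)$ for which
\begin{equation}\label{eq:ls}
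  H^k(M,\BBC)\cong\bigoplus_w \Ind_{C_W(w)}^W\chi_w ,
\end{equation}
with one summand for each conjugacy class of elements of reflection length
$k$. They proved this for symmetric groups. Douglass, Pfeiffer, and R\"ohrle
\cite{DPR1,DPR2} formulated a stronger conjecture, involving the descent
algebra and the normalizers of parabolic subgroups, and proved it for
symmetric and dihedral groups. With Bishop, they verified it in ranks three
to six \cite{I,II}, and then in ranks seven and eight \cite{III}. These
verifications list suitable characters class by class and compare the two
sides by computer. For hyperoctahedral groups of any rank, Douglass and
Tomlin \cite{DT} obtained a decomposition of the regular character of the
same kind, answering a question of Bonnaf\'e.

In this paper we give a new proof of the main theorem of \cite{III}. To each
pair of commuting automorphisms $w$, $g$ of a root system we attach a root
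of unity $\varphi_w(g)$ that is multiplicative in $g$. The theorem reduces
to the assertion that $\sum_{w\in C_W(g)}\varphi_w(g)=0$ whenever $g$ fixes
no chamber. The definition is so nearly symmetric in $w$ and $g$ that this
sum can be replaced by $\sum_{w\in C_W(g)}\varphi_g(w)$, which is the sum of
the values of a nontrivial character. The classification of root systems
enters in a few short checks, but no character tables or lists of conjugacy
classes of exceptional groups are needed. One further paragraph
(\S\ref{sec:class}) removes the bound on the rank. We know of no earlier
proof of the full statement in types $B_n$ and $D_n$ for $n\geq 9$.

Two of the ingredients are well known. The rotation number used to define
$\varphi_w$ is a form of the transfer homomorphism; applied to the letters
permuted by a symmetric group, it gives the classical characters that appear
in \cite{DPR2}. Also, a case-free comparison of the descent algebra
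representations with the homology of the intersection lattice was given by
Brauner \cite{Bra}, building on work of Bidigare \cite{Bid}, Saliola, and
Aguiar and Mahajan \cite{AM}. Lemma~\ref{lem:step1} is a version of that
comparison for normalizers, and we include a proof.

The paper is arranged as follows. In \S\ref{sec:state} we state the theorem
and reduce it to a count of chambers. The characters are constructed in
\S\ref{sec:char}. In \S\ref{sec:sum} we interchange $w$ and $g$, and in
\S\ref{sec:nontriv} we show that $\varphi_g$ is nontrivial and finish the
proof.

\section{Statement of the main theorem}\label{sec:state}

Let $(W,S)$ be a finite Coxeter system with sign character $\epsilon$. For
an isometry $g$ of $V$, write $\Fix(g)$ for its fixed space and put
$\Mov(g)=\Fix(g)^\perp$. A \emph{flat} is an intersection of reflecting
hyperplanes. The pointwise stabilizer $W_X$ of a flat $X$ is a parabolic
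subgroup, and $\Fix(w)$ is a flat for every $w$ in $W$. The Orlik-Solomon
algebra $A(W)\cong H^*(M,\BBC)$ is a direct sum of subspaces $A_X$ indexed
by flats, where $A_X$ is the top component of $A(W_X)$, lies in degree
$\codim X$, and satisfies $gA_X=A_{gX}$ (see \cite[Chapter 3]{OT}).

Fix $L\subseteq S$ and put $X_L=\Fix(W_L)$. The normalizer $N_W(W_L)$ is the
setwise stabilizer of $X_L$. It equals $W_L\rtimes N_L$, where $N_L$ is the
stabilizer of the fundamental chamber of $W_L$. Let $\alpha_L$ be the
determinant of its action on $X_L$, and let $\widetilde{\omega_L}$ be its
character on $A_{X_L}$.

For $J\subseteq L$, let $x_J$ be the sum of the minimal representatives of
the cosets $uW_J$ in $W_L$. These elements span the descent algebra of
$W_L$. Bergeron, Bergeron, Howlett, and Taylor \cite[\S7]{BBHT} construct in
it a primitive idempotent $e_L^L=\sum_{J\subseteq L}n_Jx_J$ with $n_L=1$,
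which is centralized by $N_L$. An element $w$ of $W_L$ is \emph{cuspidal} if
$\Fix(w)=X_L$. Solomon's homomorphism \cite{Sol} sends $e_L^L$ to the class
function $\sum_J n_J\Ind_{W_J}^{W_L}1$, and this is the characteristic
function of the set of cuspidal elements \cite[\S7]{BBHT}. The normalizer
acts on $\BBC W_L$ by $(un)\cdot a=unan^{-1}$, for $u\in W_L$ and $n\in
N_L$. Its character on the submodule $\BBC W_Le_L^L$ is denoted by
$\widetilde{\rho_L}$ (see \cite[\S2]{II}, where right modules are used).

For groups of rank at most eight, the following is \cite[Theorem~1]{III}.

\begin{theorem}\label{thm:main}
  Let $(W,S)$ be any finite Coxeter system, let $L\subseteq S$, and let
  $\mathcal C_L$ contain one element from each cuspidal conjugacy class of
  $W_L$. The linear characters $\varphi_w$ of $C_W(w)$ defined in
  \eqref{eq:phi} satisfy
  \[
  \widetilde{\rho_L}=\sum_{w\in\mathcal C_L}
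  \Ind_{C_W(w)}^{N_W(W_L)}\varphi_w=\alpha_L\epsilon\,\widetilde{\omega_L}.
  \]
\end{theorem}

Let $\alpha_w$ be the determinant of the action of $C_W(w)$ on $\Fix(w)$.
The reflection length of $w$ is $\codim\Fix(w)$, so inducing to $W$ and
summing over conjugacy classes of parabolic subgroups gives the following,
as in \cite[\S2]{III}.

\begin{corollary}
  For every finite Coxeter group, \eqref{eq:ls} holds with
  $\chi_w=\alpha_w\epsilon\varphi_w$, and the regular character is
  $\sum_w\Ind_{C_W(w)}^W\varphi_w$, summed over conjugacy class
  representatives.
\end{corollary}

To prove the theorem we evaluate each of the three characters at an element
$g$. Let $\CL^g$ be the set of $g$-stable flats, and for $Z\in\CL^g$ let
$f_g(Z)$ be the number of chambers of $W_Z$ that are fixed by $g$. By
induction on codimension, there is exactly one function $t_g$ on $\CL^g$
with
\begin{equation}\label{eq:rec}
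  \sum_{Y\in\CL^g,\ Y\supseteq Z}t_g(Y)=f_g(Z)\qquad(Z\in\CL^g).
\end{equation}
There are two steps.
\begin{enumerate}\setlength{\itemindent}{2.5em}
\item[\scshape Step 1.] Show that $\widetilde{\rho_L}$ and
  $\alpha_L\epsilon\,\widetilde{\omega_L}$ take the value $t_g(X_L)$ at $g$.
\item[\scshape Step 2.] Show that the sum of induced characters does too.
\end{enumerate}

\begin{lemma}\label{lem:step1}
  If $g\in N_W(W_L)$, then
  $\widetilde{\rho_L}(g)=t_g(X_L)=\alpha_L(g)\epsilon(g)\widetilde{\omega_L}(g)$.
\end{lemma}

\begin{proof}
  For the second equality, put $\mu(Y)=(-1)^{\codim Y}\Tr(g,A_Y)$ for
  $Y\in\CL^g$. If $Z\neq V$, then the standard differential makes
  $\bigoplus_{Y\supseteq Z}A_Y$ an exact complex \cite[Lemma 3.13]{OT}, so
  $\sum_{Y\in\CL^g,\,Y\supseteq Z}\mu(Y)=0$ when $Z$ is $g$-stable. Now let
  $U=\Fix(g)$ and $Z\in\CL^g$. For $v\in U$, the smallest flat containing
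  $Z$ and $v$ is $g$-stable. Hence
  $\sum_{Y\in\CL^g,\,Y\supseteq Z}\mu(Y)\,1_{U\cap Y}$ is the characteristic
  function of the set of points of $U$ on no reflecting hyperplane of $W_Z$.
  That set is a disjoint union of $f_g(Z)$ open convex cones in $U$, because
  a chamber meets $U$ exactly when it is fixed by $g$. Taking compactly
  supported Euler characteristics, as in the usual proof of Zaslavsky's
  formula, gives
  \[
  f_g(Z)=\sum_{Y\in\CL^g,\ Y\supseteq Z}(-1)^{\dim (U\cap Y^\perp)}\mu(Y)
  =\sum_{Y\in\CL^g,\ Y\supseteq Z}\det(g|_{Y^\perp})\Tr(g,A_Y).
  \]
  Thus $t_g(Y)=\det(g|_{Y^\perp})\Tr(g,A_Y)$. For $Y=X_L$ the determinant is
  $\alpha_L(g)\epsilon(g)$.

  For the first equality, identify $\BBC W_L$ with the permutation module
  $P$ of $N_W(W_L)$ on the chambers of $W_L$. The faces of the arrangement
  of $W_L$ span an algebra $\mathcal F$, in which $FF'$ is the first face
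  entered on moving from $F$ towards $F'$, and $P$ is an $\mathcal
  F$-module. We use two standard facts \cite{Bid,Bro}.
  \begin{itemize}
  \item For a flat $Y\supseteq X_L$, let $\theta_Y(F)$ be $1$ if $F\subseteq
    Y$ and $0$ otherwise. The $\theta_Y$ define a surjective homomorphism
    $\mathcal F\to\prod_Y\BBC$ with nilpotent kernel $\mathcal N$.
  \item The sum $\sigma_J$ of the faces of type $J$, which form an orbit
    $W_L/W_J$, acts on $P$ as right multiplication by $x_J$.
  \end{itemize}
  By the first fact, $\bigoplus_i\mathcal N^iP/\mathcal N^{i+1}P$ is a
  direct sum of spaces $P_Y$ on which $\mathcal F$ acts through $\theta_Y$,
  and $gP_Y=P_{gY}$. Therefore
  \begin{equation}\label{eq:trace}
    \Tr(ga,P)=\sum_{Y\in\CL^g,\ Y\supseteq X_L}\theta_Y(a)\Tr(g,P_Y)
    \qquad(a\in\mathcal F).
  \end{equation}
  Let $F$ be a face spanning a $g$-stable flat $Z$. A chamber $C$ satisfies
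  $g(FC)=C$ if and only if $gF$ is a face of $C$ and the chamber of $W_Z$
  containing $C$ is fixed by $g$. Each chamber of $W_Z$ contains exactly one
  chamber with face $gF$, so $\Tr(gF,P)=f_g(Z)$. Comparing \eqref{eq:trace}
  with \eqref{eq:rec} gives $\Tr(g,P_Y)=t_g(Y)$.

  Finally, take $a=\sum_Jn_J\sigma_J$, so that
  $\Tr(ga,P)=\widetilde{\rho_L}(g)$. If $c\in W_L$ has $\Fix(c)=Y$, then
  $\theta_Y(\sigma_J)=(\Ind_{W_J}^{W_L}1)(c)$. Hence $\theta_Y(a)$ is $1$
  for $Y=X_L$ and $0$ otherwise, and \eqref{eq:trace} gives
  $\widetilde{\rho_L}(g)=t_g(X_L)$.
\end{proof}

For {\scshape Step 2}, let $R$ be a root system of $W$. Throughout, root
systems are reduced, and each irreducible component of rank at least three
is taken to be crystallographic or the usual system of type $H_3$ or $H_4$.
This convention is inherited by the intersection of $R$ with a subspace. Let
$\Aut(R)$ be the group of isometries of the span of $R$ that preserve $R$.
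For $g\in\Aut(R)$, we write $C_W(g)$ for the group of elements of $W$ that
commute with $g$.

In \S\ref{sec:char} we define $\varphi_w(g)$ for commuting $w,g\in\Aut(R)$.
It is multiplicative in $g$, it is invariant under simultaneous conjugation,
and it does not change when $R$ is replaced by the root system of a
$g$-stable parabolic subgroup containing $w$ (Lemma~\ref{lem:sym}). The rest
of the paper is devoted to the following identity.

\begin{theorem}\label{thm:count}
  For every $g\in\Aut(R)$, the sum $\sum_{w\in C_W(g)}\varphi_w(g)$ equals
  the number of chambers of $W$ fixed by $g$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:count}]
  Let $g\in N_W(W_L)$. For $Y\in\CL^g$, let $s(Y)$ be the sum of
  $\varphi_w(g)$ over those $w\in C_W(g)$ with $\Fix(w)=Y$.
  Theorem~\ref{thm:count}, applied to the groups $W_Z$, says that $s$
  satisfies \eqref{eq:rec}. So $s(X_L)=t_g(X_L)$. By the formula for an
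  induced character, $s(X_L)$ is the value at $g$ of
  $\sum_w\Ind_{C_W(w)}^{N_W(W_L)}\varphi_w$, where $w$ runs over
  representatives of the $N_W(W_L)$-classes of cuspidal elements of $W_L$.

  These classes are the cuspidal $W_L$-classes \cite[Theorem 3.2.11]{GP}. To
  see this directly, assume that $W$ is irreducible and $L\ne S$. A
  component of $W_L$ of type $A$ has only one cuspidal class, and at most
  one component is not of type $A$. A nontrivial diagram automorphism of
  that component inverts the cuspidal elements in rank two, and is inner in
  type $E_6$. The only other possibility is type $D$, where a cuspidal class
  is determined by the lengths of its negative cycles, and hence by its
  characteristic polynomial. In each case the cuspidal classes are
  preserved. Lemma~\ref{lem:step1} now completes the proof.
\end{proof}

\section{The characters \texorpdfstring{$\varphi_w$}{phi}}\label{sec:char}

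From now on $V$ is the span of $R$. We write $|g|$ for the order of $g$,
$g_p$ for its $p$-part, and $\Phi_q$ for the $q^{\text{th}}$ cyclotomic
polynomial.

\subsection{Rotation numbers}

Let $x$ and $z$ be commuting permutations of a finite set $\Omega$. Choose
representatives $y_1,\dots,y_l$ of the $x$-orbits, let $m_i$ be the length of
the orbit of $y_i$, and write $zy_i=x^{b_i}y_{\pi(i)}$. Define
\[
r_\Omega(x,z)=\sum_{i=1}^l \frac{b_i}{m_i}\in\BBQ/\mathbb Z .
\]
Since $m_{\pi(i)}=m_i$, this is independent of the representatives and
additive in $z$. It is also additive over the orbits of $\langle
x,z\rangle$, and $k\,r_\Omega(x^k,z)=r_\Omega(x,z)$ when $k$ is prime to the
order of $x$.

Let $O$ be one orbit of $\langle x,z\rangle$, and regard $x$ and $z$ as
permutations of $O$, of orders $m$ and $m'$. Let $e=e_O$ be the order of
$\langle x\rangle\cap\langle z\rangle$. Both $x^{m/e}$ and $z^{m'/e}$
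generate this intersection, so $z^{m'/e}=(x^{m/e})^{u}$ for a unit $u=u_O$
modulo $e$. The representatives $y,zy,\dots,z^{m'/e-1}y$ show that
\begin{equation}\label{eq:orbit}
  r_O(x,z)=u_O/e_O,\qquad\text{and by symmetry}\qquad
  r_O(z,x)=u_O^{-1}/e_O,
\end{equation}
where the inverse is taken modulo $e_O$. If $\langle x,z\rangle$ acts freely
on $\Omega$, then every orbit has $mm'/e$ elements and the same $e$ and $u$,
so
\begin{equation}\label{eq:free}
  z^{|\Omega|/|x|}=x^{|x|\,r_\Omega(x,z)}.
\end{equation}

\subsection{The definition}

Let $p$ be a prime and let $x$ be a $p$-element of $\Aut(R)$. Put
\[
R(x)=\{\,\beta\in R\mid \Phi_{p^a}(x)\beta=0\text{ for some }a\geq1\,\}.
\]
Equivalently, $\beta\in R(x)$ when the $x$-orbit of $\beta$ has length $m>1$
and $\sum_{i=0}^{p-1}x^{im/p}\beta=0$. The set $R(x)$ lies in $\Mov(x)$,
depends only on $\langle x\rangle$, and is stable under every $g$ that
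commutes with $x$. For commuting $w,g\in\Aut(R)$ define
\begin{equation}\label{eq:phi}
  \varphi_w(g)=\prod_{p\text{ prime}}\tau(w_p,g),\qquad\text{where}\qquad
  \tau(x,g)=\exp\bigl(2\pi i\,r_{R(x)}(x,g)\bigr).
\end{equation}
Then $\varphi_w$ is a linear character of the centralizer of $w$ in
$\Aut(R)$. The character $\tau(w_p,\cdot\,)$ has $p$-power order, so
$\tau(w_p,g)=\tau(w_p,g_p)$.

For example, if $w=-1$, then $R(w)=R$, and taking the positive roots as
representatives gives $\varphi_w=\epsilon$ on $W$. If $w$ is a Coxeter
element of type $E_8$, then the rotation numbers $r_R(w_p,w_p)$ for
$p=2,3,5$ are $120/2$, $80/3$, and $48/5$. So $\varphi_w(w)$ has order $15$,
as in the tables of \cite{III}.

\begin{lemma}\label{lem:sym}
  If $x$ and $z$ are commuting $p$-elements of $\Aut(R)$, then
  \[
  \tau(x,z)=\exp\Bigl(2\pi i\sum_O u_O/e_O\Bigr)\quad\text{and}\quad
  \tau(z,x)=\exp\Bigl(2\pi i\sum_O u_O^{-1}/e_O\Bigr),
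  \]
  where both sums are over the orbits of $\langle x,z\rangle$ in $R(x)\cap
  R(z)$. In particular, $\varphi_w(g)$ may be computed using any $\langle
  w,g\rangle$-stable subset of $R$ that contains $R\cap\Mov(w)\cap\Mov(g)$.
\end{lemma}

\begin{proof}
  By \eqref{eq:orbit}, orbits with $e_O=1$ contribute nothing. If $e_O>1$,
  then the cyclic groups induced on $O$ by $x$ and by $z$ have the same
  subgroup of order $p$. Each of the conditions $O\subseteq R(x)$ and
  $O\subseteq R(z)$ says that the orbits of this subgroup on $O$ sum to
  zero, so the two conditions are equivalent.
\end{proof}

We also record how $\varphi_w$ behaves on reducible root systems. Suppose
that $g$ permutes the irreducible components $R_1,\dots,R_k$ of $R$
cyclically, and let $W_1$ be the reflection group of $R_1$. Restriction
$w\mapsto w_1$ is an isomorphism from $C_W(g)$ to $C_{W_1}(g^k)$. Choose
orbit representatives in $R_1$ and use their images under $g,\dots,g^{k-1}$
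in the other components. Only the passage from the last component back to
$R_1$ then contributes to a rotation number, so
\begin{equation}\label{eq:wreath}
  \varphi_w(g)=\varphi_{w_1}(g^k),
\end{equation}
with the right side computed in $R_1$.

\subsection{Balanced pairs}

Call a commuting pair $(w,g)$ \emph{balanced} if the roots of unity
$\varphi_w(g)$ and $\varphi_g(w)$ have the same order. A sufficient
condition is that for each prime $p$ there is an integer $u$ prime to $p$
with
\begin{equation}\label{eq:square}
  u_O^2\equiv u^2\pmod{e_O}\qquad\text{for all orbits $O$ of
    $\langle w_p,g_p\rangle$ in $R(w_p)\cap R(g_p)$.}
\end{equation}
Indeed, Lemma~\ref{lem:sym} then gives $\tau(w_p,g_p)=\tau(g_p,w_p)^{u^2}$.

\begin{lemma}\label{lem:two}
  Let $w$ and $g$ commute. If the stabilizer in $\langle w,g\rangle$ of each
  root has order at most two, then $(w,g)$ is balanced.
\end{lemma}

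\begin{proof}
  Put $x=w_p$ and $z=g_p$, and let $B=\langle x,z\rangle$ act on itself by
  multiplication. Write $r_B(x,z)=u/e$ in lowest terms, with $u$ prime to
  $p$. An orbit of roots has the form $O=B/K$ with $|K|\leq2$. If $K=1$,
  then \eqref{eq:square} is clear, so suppose $|K|=p=2$.

  If $K\subseteq\langle x\rangle$, then the map $B\to O$ matches the
  $x$-orbits and halves their lengths. So $u_O/e_O=2u/e$, and $u_O\equiv
  u\pmod{e_O}$. Otherwise the map sends two $x$-orbits bijectively onto each
  $x$-orbit in $O$, and $u/e=2u_O/e_O$. Then either $e_O\leq2$, or else
  $e_O=2e$ with $e$ even and $u_O\equiv u\pmod e$. In all cases
  \eqref{eq:square} holds.
\end{proof}

\section{Interchanging \texorpdfstring{$w$ and $g$}{w and g}}\label{sec:sum}

\begin{proposition}\label{prop:sum}
  Let $R$ be irreducible and $g\in\Aut(R)$. If $\varphi_g$ is nontrivial on
  $C_W(g)$, then $\sum_{w\in C_W(g)}\varphi_w(g)=0$.
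\end{proposition}

By orthogonality of characters, it is enough to prove that
\begin{equation}\label{eq:swap}
  \sum_{w\in C_W(g)}\varphi_w(g)=\sum_{w\in C_W(g)}\varphi_g(w).
\end{equation}
For $k$ prime to $|\Aut(R)|$, the map $w\mapsto w^k$ permutes $C_W(g)$, and
\[
\varphi_{w^k}(g)^k=\varphi_w(g),\qquad \varphi_g(w^k)=\varphi_g(w)^k .
\]
Averaging over $k$ replaces each term on either side of \eqref{eq:swap} by
the mean of all roots of unity of the same order. Thus \eqref{eq:swap} holds
if $(w,g)$ is balanced for every $w\in C_W(g)$. By Lemma~\ref{lem:two}, this
proves the proposition in ranks one and two.

\subsection{Groups of rank three to eight}\label{sec:eight}

Here the $\BBQ$-span $V_\BBQ$ of $R$ has dimension at most eight. (Its
dimension is the rank for Weyl groups, and twice the rank in type $H$.) Let
$w\in C_W(g)$, and put $x=w_p$ and $z=g_p$. The order of a $p$-element
acting on $V_\BBQ$ divides
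\[
q=16,\ 9,\ 5,\ 7\qquad\text{for}\qquad p=2,\ 3,\ 5,\ 7,
\]
respectively, and is $1$ for larger $p$. Modulo a proper divisor of $q$,
every unit has square $1$. So \eqref{eq:square} holds provided that all
orbits $O\subseteq R(x)\cap R(z)$ with $e_O=q$ have the same $u_O$.

Such an orbit lies in the kernel of $\Phi_q(x)$ on $V_\BBQ$, and $z=x^{u_O}$
on it. This kernel is a vector space over the $q^{\text{th}}$ cyclotomic
field, with $x$ acting as a primitive $q^{\text{th}}$ root of unity.
Different values of $u_O$ give different eigenvalues of $z$ on this space.
If two values occur, then $2\deg\Phi_q\leq\dim V_\BBQ\leq 8$. This forces
$q=5$, $\dim V_\BBQ=8$, and $\Fix(z)=0$. In types $A_8$, $B_8$, and $D_8$,
every element of order five has nonzero fixed vectors. So the proposition is
proved, unless $R$ has type $E_8$ or $H_4$ and $z=g_5$ has order five and
$\Fix(z)=0$.

In this remaining case we show directly that the sum vanishes. We have
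$\Aut(R)=W$, and the Sylow $5$-subgroups of $W$ have order $25$. Write
$w=xy$ with $x=w_5$, so that $\varphi_w(g)=\tau(x,z)\varphi_y(g)$. For fixed
$y$, the element $x$ runs over the $5$-elements of $C_W(g)\cap C_W(y)$. This
group has $z$ in its center, so distinct Sylow $5$-subgroups of it meet in
$\langle z\rangle$. It therefore suffices to show that $\sum_{x\in
  D}\tau(x,z)=0$ when $D=\langle z\rangle$, and when $D$ is a subgroup of
order $25$ containing $z$.

If $c$ has order five, then $R(c)=R\cap\Mov(c)$. As $a$ runs over the
residues modulo $5$, the numbers $\tau(c^a,c)$ are the
$(|R(c)|/5)^{\text{th}}$ powers of the five fifth roots of unity. Hence
\begin{equation}\label{eq:five}
  \sum_{a=0}^4\tau(c^a,c)=0\qquad\text{if $25$ does not divide $|R(c)|$.}
\end{equation}
Since $|R(z)|$ is $240$ or $120$, this settles $D=\langle z\rangle$. If
$|D|=25$, then by Sylow's theorem $D$ lies in a reflection subgroup of type
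$A_4\times A_4$ or $I_2(5)\times I_2(5)$. So $D=\langle
c_1\rangle\times\langle c_2\rangle$, where $\Mov(c_1)\perp\Mov(c_2)$ and
$|R(c_i)|$ is $20$ or $10$. As $\Fix(z)=0$, the generators may be chosen
with $z=c_1c_2$. Multiplicativity and Lemma~\ref{lem:sym} give
\[
\tau(c_1^ac_2^b,z)=\tau(c_1^a,c_1)\,\tau(c_2^b,c_2),
\]
and the sum over $D$ vanishes by \eqref{eq:five}.

\subsection{Classical groups}\label{sec:class}

This subsection is needed only in ranks greater than eight. Realize $R$ in
$\BBR^n$ in the usual way, with standard basis $v_1,\dots,v_n$. Then
$\Aut(R)$ consists of signed permutations. Given $w\in C_W(g)$, call the
orbits of $\langle w,g\rangle$ on the coordinate lines \emph{blocks}. For a
block $I$, let $w_I$ and $g_I$ agree with $w$ and $g$ on $\BBR^I$ and fix
the other basis vectors. Let $\varphi^I$ denote \eqref{eq:phi} for the root
system $R\cap\BBR^I$. Then
\begin{equation}\label{eq:blocks}
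  \varphi_w(g)=\prod_I\varphi^I_{w_I}(g_I)\qquad\text{and}\qquad
  \varphi_g(w)=\prod_I\varphi^I_{g_I}(w_I).
\end{equation}
In type $A$ this follows from Lemma~\ref{lem:sym}, because every root in
$\Mov(w)$ is supported on a single cycle of $w$. In types $B$ and $D$, the
elements $g_I$ and $w_I$ lie in $\Aut(R)$ and commute with both $w$ and $g$.
So we may expand $\varphi_w(\prod_I g_I)$ and $\varphi_g(\prod_I w_I)$, and
apply Lemma~\ref{lem:sym} to each factor.

The group $\langle w_I,g_I\rangle$ is abelian and transitive on the
coordinate lines of $\BBR^I$, so only its identity element fixes a vector
$v_i$ with $i\in I$. The stabilizer of a root $\pm v_i\pm v_j$ therefore
acts freely on its two summands, and has order at most two. By
Lemma~\ref{lem:two}, corresponding factors in the two products
\eqref{eq:blocks} have the same order.

For integers $k_I$ prime to $2^nn!$, the map $w\mapsto\prod_Iw_I^{k_I}$
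permutes the elements of $C_W(g)$ with a given set of blocks. (In type $D$,
note that an odd power preserves the parity of the number of sign changes.)
Averaging over the $k_I$ independently replaces each factor in
\eqref{eq:blocks} by the mean of all roots of unity of the same order. This
proves \eqref{eq:swap}, and with it Proposition~\ref{prop:sum}. \qed

\section{Proof of Theorem~\ref{thm:count}}\label{sec:nontriv}

An element $g$ of $\Aut(R)$ fixes a chamber if and only if $\Fix(g)$ lies in
no reflecting hyperplane, that is, if and only if $\Mov(g)$ contains no
root. The elements that arise in the next proof are regular in the sense of
Springer \cite{Spr}, but we need none of that theory.

\begin{proposition}\label{prop:nontriv}
  If $g\in\Aut(R)$ fixes no chamber, then $\varphi_g$ is nontrivial on
  $C_W(g)$.
\end{proposition}

\begin{proof}
  Let $U$ be minimal among the $g$-stable subspaces of $\Mov(g)$ that
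  contain a root. The reflection group of $R\cap U$ acts trivially on
  $U^\perp$, so by Lemma~\ref{lem:sym} we may replace $R$ by $R\cap U$. We
  may thus assume that
  \begin{equation}\label{eq:min}
    \text{$\Fix(g)=0$, and the $g$-orbit of every root spans $V$.}
  \end{equation}
  Then the centralizer of $g$ in $\Aut(R)$ acts freely on $R$. By
  Lemma~\ref{lem:two}, it suffices to find $h\in C_W(g)$ with
  $\varphi_h(g)\neq1$. Moreover, $g$ permutes the $k$ components of $R$
  cyclically, and $g^k$ satisfies \eqref{eq:min} on each of them. So by
  \eqref{eq:wreath} we may assume that $R$ is irreducible. Let $n$ be its
  rank and put $d=|g|$. Note that $d$ divides $|R|$.

  Suppose that $h\in C_W(g)$ and that no nonidentity power of $h$ has a
  nonzero fixed vector. Then $R(h_p)=R$ for each prime $p$ dividing $|h|$.
  By \eqref{eq:free}, $\tau(h_p,g)=1$ if and only if $g^{|R|/|h_p|}=1$.
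  Hence
  \begin{equation}\label{eq:crit}
    \varphi_h(g)=1\quad\text{if and only if}\quad
    d\,|h|\text{ divides }|R|.
  \end{equation}
  If $n=1$, take $h=g=-1$. If $n=2$, then $g$ is a rotation with $d\geq3$,
  and we take for $h$ a rotation in $W$ of order $|R|/2$. In both cases
  $d\,|h|>|R|$.

  Let $n\geq3$. Suppose that a power $y\neq1$ of $g$ has a nonzero fixed
  vector. Then $\Mov(y)$ is a proper $g$-stable subspace, so it contains no
  root. Thus $y$ fixes a chamber and is a nontrivial diagram automorphism.
  There is none in type $H$. In the crystallographic types $y$ fixes the
  highest root, which contradicts freeness. It follows that every eigenvalue
  of $g$ has order $d$. The eigenvalues are distinct by \eqref{eq:min}, so
  \[
  n\leq\deg\Phi_d .
  \]
  In particular $d\geq n+1$, and $d\geq2n$ if $d$ is even. Let $m$ be the
  order of $g$ modulo $W$, which divides $d$, and take $h=g^m$. By
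  \eqref{eq:crit}, it remains to check that $d^2$ does not divide $m|R|$.
  \begin{itemize}
  \item In type $A_n$ we have $|R|=n(n+1)$ and $m\leq2$. If $m=1$, then
    $d^2\geq(n+1)^2>|R|$. If $m=2$, then $d^2\geq4n^2>2|R|$.
  \item In type $B_n$, and in type $D_n$ with $n\geq5$, the element $g$ is a
    signed permutation with $\Fix(g)=0$, so $d$ is even. Then $d^2\geq4n^2$,
    while $m|R|$ is $2n^2$ in type $B_n$ and at most $4n(n-1)$ in type
    $D_n$.
  \item In types $D_4$, $F_4$, $E_6$, $E_7$, $E_8$, $H_3$, and $H_4$, the
    number $m|R|$ is one of
    \[
    24,\ 30,\ 48,\ 72,\ 120,\ 126,\ 144,\ 240,
    \]
    and $144$ occurs only in type $E_6$. If $d^2$ divides it, then either
    $d\in\{1,2,3,4,6\}$, or $d=12$ and $n=6$. Both contradict
    $n\leq\deg\Phi_d$.\qedhere
  \end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
  Both sides are products over the orbits of $g$ on the irreducible
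  components of $R$. For an orbit of length $k$, the chambers fixed by $g$
  correspond to the chambers of one component fixed by $g^k$. So by
  \eqref{eq:wreath} we may assume that $R$ is irreducible.

  If $g$ fixes a chamber, then $R\cap\Mov(g)$ is empty, and every
  $\varphi_w(g)$ equals $1$ by Lemma~\ref{lem:sym}. The sum is then
  $|C_W(g)|$. This is the number of fixed chambers, since $C_W(g)$ permutes
  them simply transitively. If $g$ fixes no chamber, then the sum is zero by
  Propositions~\ref{prop:sum} and~\ref{prop:nontriv}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Aguiar and S.~Mahajan, \emph{Topics in hyperplane
    arrangements}, Math. Surveys Monogr. 226, Amer. Math. Soc., 2017.

\bibitem{BBHT} F.~Bergeron, N.~Bergeron, R.~B. Howlett, and D.~E. Taylor,
  \emph{A decomposition of the descent algebra of a finite Coxeter group},
  J. Algebraic Combin. 1 (1992), 23--44.

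\bibitem{Bid} T.~P. Bidigare, \emph{Hyperplane arrangement face algebras and
    their associated Markov chains}, Ph.D. thesis, University of Michigan,
  1997.

\bibitem{I} M.~Bishop, J.~M. Douglass, G.~Pfeiffer, and G.~R\"ohrle,
  \emph{Computations for Coxeter arrangements and Solomon's descent algebra:
    Groups of rank three and four}, arXiv:1110.0120.

\bibitem{II} M.~Bishop, J.~M. Douglass, G.~Pfeiffer, and G.~R\"ohrle,
  \emph{Computations for Coxeter arrangements and Solomon's descent algebra
    II: Groups of rank five and six}, arXiv:1201.4775.

\bibitem{III} M.~Bishop, J.~M. Douglass, G.~Pfeiffer, and G.~R\"ohrle,
  \emph{Computations for Coxeter arrangements and Solomon's descent algebra
    III: Groups of rank seven and eight}, arXiv:1403.6227.

\bibitem{Bra} S.~Brauner, \emph{Eulerian representations for real reflection
    groups}, arXiv:2005.05953.

\bibitem{Bro} K.~S. Brown, \emph{Semigroups, rings, and Markov chains},
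  J. Theoret. Probab. 13 (2000), 871--938.

\bibitem{DPR1} J.~M. Douglass, G.~Pfeiffer, and G.~R\"ohrle, \emph{An
    inductive approach to Coxeter arrangements and Solomon's descent
    algebra}, J. Algebraic Combin. 35 (2012), 215--235.

\bibitem{DPR2} J.~M. Douglass, G.~Pfeiffer, and G.~R\"ohrle,
  \emph{Cohomology of Coxeter arrangements and Solomon's descent algebra},
  Trans. Amer. Math. Soc. 366 (2014), 5379--5407.

\bibitem{DT} J.~M. Douglass and D.~E. Tomlin, \emph{A decomposition of the
    group algebra of a hyperoctahedral group}, arXiv:1611.03572.

\bibitem{GP} M.~Geck and G.~Pfeiffer, \emph{Characters of finite Coxeter
    groups and Iwahori-Hecke algebras}, Oxford University Press, 2000.

\bibitem{LS} G.~I. Lehrer and L.~Solomon, \emph{On the action of the
    symmetric group on the cohomology of the complement of its reflecting
    hyperplanes}, J. Algebra 104 (1986), 410--424.

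\bibitem{OT} P.~Orlik and H.~Terao, \emph{Arrangements of hyperplanes},
  Springer-Verlag, 1992.

\bibitem{Sol} L.~Solomon, \emph{A Mackey formula in the group ring of a
    Coxeter group}, J. Algebra 41 (1976), 255--264.

\bibitem{Spr} T.~A. Springer, \emph{Regular elements of finite reflection
    groups}, Invent. Math. 25 (1974), 159--198.

\end{thebibliography}

\end{document}
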